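# Conway mutation preserves the local equivalence class of the knot Floer complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zibrowius proved that Conway mutation preserves the hat version of link Floer homology with its relative δ-grading. For knots, we extend mutation invariance to the principal summand of the full complex over 𝔽₂[U,V], with both absolute gradings. Hence τ, ε, ν⁺, Υ, all V_k, and the correction terms of all nonzero surgeries are mutation invariants. A separate elementary argument proves the same for the instanton invariant τ♯.

## 1. Introduction

Let $\mathbb F=\mathbb F_2$, $R=\mathbb F[U,V]$ and $\mathbb K=\mathbb F(U,V)$. The full knot Floer complex $CFK(K)$ of a knot in an integer homology sphere is a finitely generated free $R$-complex. It is bigraded by $(\mathrm{gr}_w,\mathrm{gr}_z)$, with $\deg U=(-2,0)$ and $\deg V=(0,-2)$. Its Alexander grading is $A=(\mathrm{gr}_w-\mathrm{gr}_z)/2$.

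We always use *minimal* models, whose differential vanishes when all variables are set to zero. Setting $U=V=0$ then gives $\widehat{HFK}(K)$.

The homology of $CFK(K)\otimes\mathbb K$ is one-dimensional. So exactly one indecomposable summand of $CFK(K)$ has nonzero homology over $\mathbb K$. We call it the *principal summand* $P(K)$. It is well defined by the Krull–Schmidt theorem.

### Previous results

- Bigraded $\widehat{HFK}$ is not mutation invariant (Ozsváth–Szabó [OS1]). So neither is the whole complex $CFK$.
- Relatively δ-graded $\widehat{HFL}$ is mutation invariant (Zibrowius [Zi]), as conjectured by Baldwin and Levine [BL].
- Invariance of τ was known for special families (Lambert-Cole [L1, L2]) and for thin knots. Baldwin and Sivek [BS] record the general case as open, for both τ and τ♯.
- In Khovanov theory, Kotelskiy, Watson and Zibrowius proved mutation invariance of the Rasmussen invariants [KWZ1] and of the reduced homology of knots over any field [KWZ2].

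To my knowledge, [Zi] is the strongest general result on the Heegaard Floer side. It gives no information about the differential of $CFK$.

### New results

**Theorem 1.** *Let $K$ and $K'$ be Conway mutant knots in an integer homology sphere. There are $R$-linear chain maps of bidegree $(0,0)$*
$$CFK(K)\to CFK(K'),\qquad CFK(K')\to CFK(K)$$
*which induce isomorphisms on homology after inverting $UV$. That is, the two complexes are locally equivalent. Moreover, $P(K)\cong P(K')$ as absolutely bigraded complexes over $R$.*

**Corollary 2.** *Let $K$ and $K'$ be as above.*

1. *We have $CFK(K)\cong P\oplus M$ and $CFK(K')\cong P\oplus M'$, where $M$ and $M'$ have the same rank and become acyclic after inverting $UV$. If $CFK(K)$ is indecomposable, the whole bigraded complex is preserved.*
2. *If the knots lie in $S^3$, they have the same $\tau,\nu,\nu^+,\varepsilon,\Upsilon,V_k$ and $\varphi_j$. For every rational $r\neq0$, the manifolds $S^3_r(K)$ and $S^3_r(K')$ have the same correction terms.*

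The equality of ranks in (1) uses [Zi]. The invariants in (2) depend only on the local equivalence class [H, DHST, NW].

Write $rK$ for the reverse of $K$ and $-K$ for its concordance inverse.

**Theorem 3.** *If $K,K'\subset S^3$ are Conway mutants, then at least one of*
$$K\#K\#-(K'\#K'),\qquad K\#rK\#-(K'\#rK')$$
*has smooth four-genus at most one. Hence every integer-valued concordance homomorphism $\lambda$ with $|\lambda|\le g_4$ and $\lambda(rK)=\lambda(K)$ is mutation invariant. In particular, τ♯ is mutation invariant.*

The proofs of Theorems 1 and 3 are independent of [Zi]. We treat knots only, and we do not determine how $M$ and $M'$ differ.

The idea for Theorem 1 is as follows. A trace twisted by the mutation produces two maps $CFK(K)\to CFK(K')$, with the bidegrees of $U$ and $V$. We want to divide them by $U$ and $V$. The obstruction to doing so turns out to be the trace of a nilpotent operator.

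## 2. Input from link Floer homology

Every link component carries one $w$ and one $z$ basepoint. A two-component link has a complex over
$$\tilde R=\mathbb F[U_1,V_1,U_2,V_2],$$
with Alexander gradings $A_1+A_2=A$. Setting $U_i=U$ and $V_i=V$ gives its complex over $R$.

Let $\Phi_i$ and $\Psi_i$ be the derivatives of the matrix of $\partial$ with respect to $U_i$ and $V_i$. They are chain maps, and they descend to the complex over $R$. The maps $\Phi_i$ have bidegree $(1,-1)$ and the maps $\Psi_i$ have bidegree $(-1,1)$. Their $A_1$-degrees are
$$\Phi_1:+1,\qquad \Psi_1:-1,\qquad \Phi_2,\Psi_2:0.$$
For knots we write $\phi,\psi$ for the two derivatives.

A hat denotes reduction modulo all variables. Homotopic maps of minimal complexes have equal reductions. The lowest-order terms of the equations $\partial^2=0$, $\partial f=f\partial$ and $\partial c=0$ give the following.

**(D)** On the reduction of a minimal complex over a polynomial ring, the derivatives commute and square to zero. They commute with reductions of chain maps, and kill reductions of cycles, defined over that ring.

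We use five properties of Zemke's link Floer TQFT. A *decoration* divides an oriented surface $\Sigma\subset W$ into regions $\Sigma_w$ and $\Sigma_z$ containing the corresponding basepoints. All our 4-manifolds have $H_1=H_2=0$, so Spin$^c$ structures are omitted.

**(Z1) Functoriality [Z1].** Decorated link cobordisms, with a variable assigned to each region, induce chain maps that are well defined up to homotopy. These respect diffeomorphisms, composition, disjoint union (as tensor product), and identification of variables.

**(Z2) Gradings [Z2, Theorem 1.4 and its multigraded version].** In Zemke's normalization, the map changes $\mathrm{gr}_w$ by
$$-\tfrac12\chi(W)+\chi(\Sigma_w)-\tfrac12\#\{w\text{ basepoints on }\partial\Sigma\},$$
and similarly for $\mathrm{gr}_z$. If $\Sigma=\Sigma_1\sqcup\Sigma_2$ respects the numbering of link components, it changes $A_i$ by $\frac12(\chi(\Sigma_{i,w})-\chi(\Sigma_{i,z}))$.

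For two-component links we subtract $\frac12$ from both of Zemke's Maslov gradings.

**(Z3) Cuts and bypasses [Z3, Lemmas 4.1 and 1.4].** Cutting $\Sigma_w$ by a thin $z$-strip parallel to a boundary circle composes the map with that circle's $\Phi$. Cutting $\Sigma_z$ in the same way gives its $\Psi$.

Suppose three decorations agree outside a disc, and inside it are the three rotations of three parallel arcs. Then they form a *bypass triple*, and the sum of their maps is null-homotopic.

**(Z4) Reversal.** Reversing the Heegaard surface and exchanging the α- and β-curves identifies the complex of $(L,\mathbf w,\mathbf z)$ with that of $(rL,\mathbf w,\mathbf z)$. This identification is linear, preserves gradings, and squares to the identity. It intertwines the map of a decorated surface with the map of the oppositely oriented surface with the same decoration.

Indeed, reversal is the composite of conjugation and of exchanging the names $w$ and $z$ in a fixed diagram [DMS, §3]. Conjugation commutes with cobordism maps by [Z3, Theorem 1.3]. Exchanging names does so because the construction in [Z1] is symmetric in $w$ and $z$.

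**(Z5) Nonvanishing.** Let $\Sigma$ be a connected cobordism between knots in a homology cobordism $W$ of homology spheres. If $\Sigma_w$ is a strip joining the two knots, the map is an isomorphism on homology after inverting $UV$.

For $S^3$ this is contained in [Z2, Theorem 1.7]. In general, the map is homogeneous, and at $V=1$ it is the Ozsváth–Szabó map of $W$ [Z1, Theorem C]. That map is an isomorphism on $HF^\infty$ [OS2].

## 3. Tangles and polygon cobordisms

### Reduction to one mutation

Fix four points NW, NE, SW, SE on $S^2$. A *tangle* is a homology ball, with boundary identified with $S^2$, containing two arcs that enter at NW and SE and leave at NE and SW. It is *vertical* if strand 1 joins NW to SW and strand 2 joins SE to NE. Otherwise it is *horizontal*.

Write $L(X,Y)=(-X)\cup Y$, where $-X$ has the orientations of both the ball and the arcs reversed.

Let $m$ be the rotation of $S^2$ by $\pi$ about the horizontal axis. It exchanges NW with SW and NE with SE. Define $X^*$ by composing the boundary identification of $X$ with $m$ and reversing its arcs. Then $X^{**}=X$, and

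$$L(X^*,Y^*)\text{ is canonically the reverse of }L(X,Y).\tag{1}$$

A Conway sphere splits a knot into two tangles that pair the four points differently. For each of these tangles, one of the three mutation involutions exchanges the two ends of each of its strands. The third involution is the product of these two.

Mutation does not change the pairings. Mutating one side or the other gives the same knot up to reversal, which does not affect $CFK$ by (Z4). So it suffices to treat
$$K=L(S,T),\qquad K'=L(S,T^*),$$
with $S$ horizontal and $T$ vertical.

From now on $X,Y,Z\in\{T,T^*\}$, regarded as two distinct symbols. Let $Q$ be the crossingless horizontal tangle in $B^3$.

### Basepoints

Mark an interior point on each strand of $T$, and hence of $T^*$. We use these marks as basepoints.

- On the tangle $Y$ in $L(S,Y)$, $L(Q,Y)$ or $L(X,Y)$, strand 1 carries $w$ and strand 2 carries $z$.
- On the tangle $-X$ in $L(X,Y)$, strand 1 carries $z$ and strand 2 carries $w$.

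The link $L(X,Y)$ has two components $L_1,L_2$, numbered like the strands. Its linking number is zero. This is clear for $X=Y$. For $X\ne Y$, the link $L(Y,X)$ is both the reverse and the mirror reverse of $L(X,Y)$. Thus $A_1$ takes integer values.

Let $\tilde C(X,Y)$ be the minimal complex of $L(X,Y)$ over $\tilde R$, with a homogeneous basis. Put
$$C(X,Y)=\tilde C(X,Y)\otimes_{\tilde R}R,\qquad N(X)=CFK(L(Q,X)).$$

### Cobordisms

Take a cyclic word of tangles $(X_1,\dots,X_k)$ in homology balls $B_j$. Let $\Pi$ be a $2k$-gon. Glue the pieces $B_j\times I$ to $S^2\times\Pi$ along alternate sides of $\Pi$, obtaining
$$W=(S^2\times\Pi)\cup\bigcup_j(B_j\times I),\qquad
\Sigma=(\{4\text{ points}\}\times\Pi)\cup\bigcup_j(X_j\times I).$$
The boundary is the disjoint union of the links $L(X_j,X_{j+1})$. The manifold $W$ has the homology of $S^4$ minus $k$ balls. For $k=2$ the pair is a product. Gluing two such cobordisms along a boundary link gives the cobordism of the glued polygon.

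For each marked point $p$ on a vertical tangle, call $p\times I$ a *seam*. The seams divide $\Sigma$ into a northern and a southern part.

The *positive decoration* declares the north to be $\Sigma_w$ and the south to be $\Sigma_z$. The *negative decoration* does the opposite. In both cases we push the ends of the seams slightly off the basepoints, so that each basepoint lies in the region of its own type. Positive decorations glue to positive decorations.

With positive decorations, the words $(X)$, $(X,Y,Z)$ and $(Q,X,Y)$ give, respectively,
$$1\in\tilde C(X,X),$$
$$\tilde C(Y,Z)\otimes_{\tilde R}\tilde C(X,Y)\to\tilde C(X,Z),\quad b\otimes a\mapsto ba,$$
$$\mu:N(X)\otimes_R C(X,Y)\to N(Y).$$
The first two are defined over $\tilde R$ because their surfaces have one component for each strand. Write $\rho(a)=\mu(-\otimes a)$. If $a\in\tilde C(X,Y)$, then $\rho(a)$ refers to its image in $C(X,Y)$.

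Cut a polygon with four tangles into two triangles in both possible ways. By (Z1), the product is associative up to homotopy, and
$$\rho(ba)\simeq\rho(b)\rho(a).\tag{2}$$
Here the homotopy is one of maps on the triple tensor product. Likewise, $1$ is a homotopy unit and $\rho(1)\simeq\mathrm{id}$.

Finally, running the cobordism $(S,T^*,T)$ backwards gives
$$n:CFK(K)\to CFK(K')\otimes_R C(T^*,T).$$

In all these surfaces, each component has one $w$-disc and one $z$-disc. By (Z2), the unit, the product and $\mu$ have bidegree $(0,0)$, while $n$ has bidegree $(-1,-1)$. The unit and the product also preserve $A_1$.

**Lemma 4.** *The homology of $C(X,Y)\otimes\mathbb K$ has a basis $\xi^+,\xi^-$, of even and odd $\mathrm{gr}_w$ respectively, with $\Psi_1\xi^-=U\xi^+$. On homology over $\mathbb K$, the map $\rho(\xi^+)$ is an isomorphism, and $n$ sends a generator to a generator tensored with $\xi^-$.*

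*Proof.* After inverting all variables, $\tilde C(X,Y)$ is obtained from the two-basepoint complex $CF^\infty$ of a homology sphere by substituting $U_iV_i$ for its variables. By the stabilization formula [OS3, Proposition 6.5], it is homotopy equivalent to the complex
$$\partial\xi^-=(U_1V_1+U_2V_2)\xi^+,$$
with $\xi^+$ even. Chain maps commute with $\Psi_1$ up to homotopy, as one sees by differentiating $\partial f=f\partial$. This proves the first claim.

The ambient manifold of $L(X,Y)$ is the double of a homology ball, so it bounds a homology 4-ball. Cap off the link in that 4-ball with a connected oriented surface. Decorate the cap so that its $w$-region is two small half-discs around the $w$ basepoints.

After capping, the cobordisms defining $\mu$ and $n$ satisfy (Z5). So $\mu$ and $n$ are nonzero on homology over $\mathbb K$. The homology of a knot complex over $\mathbb K$ is one-dimensional and even. Since $\mu$ is even and $n$ is odd, the remaining claims follow. ∎

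## 4. The mutation symmetry

Rotation of $B^3$ identifies $Q^*$ with $Q$. Hence (1) and (Z4) give grading-preserving linear isomorphisms
$$\iota:\tilde C(X,Y)\to\tilde C(X^*,Y^*),\qquad \eta:N(X)\to N(X^*).$$
Since the rotation is an involution, $\eta^2\simeq\mathrm{id}$.

The corresponding identification of the cobordisms $(Q,X,Y)$ and $(Q,X^*,Y^*)$ preserves basepoints and exchanges north with south. Let $\mu^-$ be the map of the negative decoration. Then (Z4) gives
$$\eta\mu\simeq\mu^-(\eta\otimes\iota).\tag{3}$$

We now reduce modulo the variables. Put
$$\mathcal N=\hat N(T)\oplus\hat N(T^*),\qquad \mathcal E=\bigoplus_{X,Y}\hat C(X,Y).$$
Then $\mathcal E$ is a finite-dimensional algebra, graded by $\mathrm{gr}_w$, $\mathrm{gr}_z$ and $A_1$, in which non-composable products are zero. By (2), $\rho$ is a representation of $\mathcal E$ on $\mathcal N$.

On $\mathcal N\otimes\mathcal E$ we have six commuting square-zero operators: $\phi,\psi$ on the first factor, and $\Phi_i,\Psi_i$ on the second. By (D), $\eta$ commutes with $\phi$ and $\psi$, and
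$$\phi\mu=\mu(\phi+\Phi_1+\Phi_2),\qquad \psi\mu=\mu(\psi+\Psi_1+\Psi_2).\tag{4}$$
Define a second involution of $\mathcal N$ by
$$\eta'=\eta(1+\phi\psi).$$

**Proposition 5.** *On $\mathcal N\otimes\mathcal E$,*
$$\eta\mu(\eta\otimes1)=\mu\,\Gamma\,(1\otimes\iota),\qquad
\eta'\mu(\eta'\otimes1)=\mu\,\Gamma'\,(1\otimes\iota),$$
*where*
$$\Gamma=(1+\phi\Psi_1)(1+\Phi_2\psi)(1+\Phi_2\Psi_1),$$
$$\Gamma'=(1+\phi\Psi_2)(1+\Phi_1\psi)(1+\Phi_1\Psi_2)(1+\Phi_1\Psi_1)(1+\Phi_2\Psi_2).$$

*Proof.* We first record two bypass relations on a pair of pants. They are of the kind used in Zemke's connected sum formula [Z3], and they do not depend on how the surface is embedded.

Draw the pants as a disc with outer boundary $c_0$, left hole $c_1$ and right hole $c_2$. Put three seams on the horizontal axis. From left to right, let them join
$$z(c_0)\text{ to }z(c_1),\qquad w(c_1)\text{ to }z(c_2),\qquad w(c_2)\text{ to }w(c_0).\tag{5}$$
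Dividing arcs end at the top point $t_i$ and the bottom point $b_i$ of each $c_i$.

Consider the decoration with arcs $t_1b_1,\ t_0b_0,\ t_2b_2$, crossing the middle seam in this order. Its two bypass partners, formed in a disc around these three crossings, have arcs
$$\{t_0t_1,\ b_1t_2,\ b_2b_0\}\qquad\text{and}\qquad\{b_0b_1,\ t_1b_2,\ t_2t_0\}.$$
These are the positive and the negative decorations. The first decoration is obtained from either of them by cutting $\Sigma_w$ at $c_1$ and $\Sigma_z$ at $c_2$. So:

**(a)** Changing the sign of the decoration inserts $1+\Phi_{c_1}\Psi_{c_2}$.

For either sign, $\Sigma_z$ is a neighbourhood of a tripod. Cutting its three legs, one at a time, gives a bypass triple. So:

**(b)** Inserting $\Psi_{c_0}$ is the same as inserting $\Psi_{c_1}+\Psi_{c_2}$.

The surface of $(Q,X,Y)$ is a four-holed sphere. Its seams join the boundary circles in the cyclic order
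$$L(Q,X),\quad L_1,\quad L(Q,Y),\quad L_2.$$
Separate the first two circles from the last two by a circle $c$ that crosses two seams once each. Put a $w$ where $c$ crosses the seam of strand 1 of $Y$. Put a $z$ where it crosses the seam of strand 2 of $X$.

Both resulting pairs of pants have the pattern (5), with
$$(c_1,c_2,c_0)=(L(Q,X),L_1,c)\qquad\text{and}\qquad(c_1,c_2,c_0)=(L_2,c,L(Q,Y)).$$
By (a), changing the sign on the second inserts $1+\Phi_2\Psi_c$. By (b), applied to the first, this equals $1+\Phi_2(\psi+\Psi_1)$. Changing the sign on the first inserts $1+\phi\Psi_1$. Therefore $\mu^-=\mu\Gamma$, and (3) gives the first formula.

By (4), replacing $\eta$ by $\eta'$ multiplies $\Gamma$ by
$$(1+\phi\psi)\bigl(1+(\phi+\Phi_1+\Phi_2)(\psi+\Psi_1+\Psi_2)\bigr).$$
The second factor is the product of the nine involutions $1+pq$, with $p\in\{\phi,\Phi_1,\Phi_2\}$ and $q\in\{\psi,\Psi_1,\Psi_2\}$. Four of these cancel against $(1+\phi\psi)\Gamma$. The other five form $\Gamma'$. ∎

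## 5. Twisted traces

Let $G$ act on the part of $\mathcal N$ in Alexander grading $j$ by $\binom j2\bmod2$. For $a\in\mathcal E$ of bidegree $(0,0)$, define
$$t(a)=\operatorname{tr}(\rho(a)\eta),\qquad
t'(a)=\operatorname{tr}(\rho(a)\eta'),\qquad
u(a)=\operatorname{tr}(G\rho(a)\eta').$$
Write $a_k$ for the component of $a$ with $A_1=k$.

**Lemma 6.** *If $k<0$, then $t(a_k)=0$. If $k>0$, then $t'(a_k)=u(a_k)=0$.*

*Proof.* Consider the operators $\rho(b)\phi^i\psi^j$ on $\mathcal N$, with $b\in\mathcal E$ homogeneous and $i,j\in\{0,1\}$. Let $\mathcal F_k$ be spanned by those with $A_1(b)+i\le k$. Let $\mathcal F'_k$ be spanned by those with $A_1(b)-j\ge k$.

Equation (4) says that
$$[\phi,\rho(b)]=\rho((\Phi_1+\Phi_2)b),\qquad[\psi,\rho(b)]=\rho((\Psi_1+\Psi_2)b).\tag{6}$$
Together with the $A_1$-degrees of the derivatives, this gives
$$\mathcal F_k\mathcal F_l\subset\mathcal F_{k+l},\qquad \mathcal F'_k\mathcal F'_l\subset\mathcal F'_{k+l}.$$
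Since $\mathcal E$ is finite-dimensional, $\mathcal F_k=0$ for $k\ll0$ and $\mathcal F'_k=0$ for $k\gg0$.

No term of $\Gamma$ increases $A_1(b)+i$, and no term of $\Gamma'$ decreases $A_1(b)-j$. As $\iota$ preserves $A_1$, Proposition 5 gives
$$\eta\rho(a_k)\eta\in\mathcal F_k,\qquad \eta'\rho(a_k)\eta'\in\mathcal F'_k.$$
Hence $(\rho(a_k)\eta)^2\in\mathcal F_{2k}$ and $(\rho(a_k)\eta')^2\in\mathcal F'_{2k}$.

So $\rho(a_k)\eta$ is nilpotent for $k<0$, and $\rho(a_k)\eta'$ is nilpotent for $k>0$. The latter preserves the Alexander grading, so it commutes with $G$. All three traces therefore vanish as claimed. ∎

**Lemma 7.** *For $a\in\mathcal E$ of bidegree $(0,0)$,*
$$\sum_{k\text{ odd}}t(a_k)=u\bigl((\Psi_1\Phi_2a)_0\bigr).$$

*Proof.* The number $\binom{j+1}2+\binom{j-1}2$ is always odd. Since $\phi$ and $\psi$ change the Alexander grading by $+1$ and $-1$, it follows that
$$G\phi\psi+\psi G\phi+\phi G\psi+\psi\phi G=\phi\psi.$$
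By cyclicity of the trace, every endomorphism $B$ of $\mathcal N$ satisfies
$$\operatorname{tr}(G[\phi,[\psi,B]])=\operatorname{tr}(B\phi\psi).$$
Take $B=\rho(a_k)\eta'$. Using (6) and $\eta'\phi\psi=\eta+\eta'$, we obtain
$$t(a_k)+t'(a_k)=u\bigl((\Phi_1+\Phi_2)(\Psi_1+\Psi_2)a_k\bigr).$$

Suppose $k>0$. By Lemma 6, $t'(a_k)=0$, and $u$ kills every term of positive $A_1$-degree. The only term that can survive on the right is $\Psi_1\Phi_2a_k$ with $k=1$. Thus $t(a_1)=u(\Psi_1\Phi_2a_1)$, and $t(a_k)=0$ for $k>1$. Lemma 6 disposes of negative $k$. ∎

Let $E$ be the part of $H_*(\tilde C(T,T))$ with $\mathrm{gr}_w=\mathrm{gr}_z=A_1=0$. It is a finite-dimensional unital $\mathbb F$-algebra. Through $\rho$ it acts on the one-dimensional space $H_*(N(T)\otimes\mathbb K)$. For degree reasons the scalars lie in $\mathbb F$, so we obtain a unital homomorphism $\chi_E:E\to\mathbb F$.

Write $1$ as a sum of primitive idempotents, and choose one of them, $e$, with $\chi_E(e)=1$. The algebra $eEe$ is local, with nilpotent maximal ideal $eEe\cap\ker\chi_E$. Since $(eb)^{j+1}=(ebe)^jb$, we have
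$$b\in E,\ \chi_E(b)=0\quad\Longrightarrow\quad eb\text{ is nilpotent}.\tag{7}$$
We also write $e$ for a homogeneous cycle representing this class.

**Proposition 8.** *If $a\in C(T^*,T)$ is a cycle of bidegree $(0,0)$, then*
$$\sum_{k\text{ odd}}t(\hat e\,\hat a_k)=0.$$

*Proof.* Put $\alpha=U_1+U_2$ and $\beta=V_1+V_2$. Lift $a$ to $\tilde a\in\tilde C(T^*,T)$ of bidegree $(0,0)$. As $a$ is a cycle, there are bihomogeneous $x,x'$ with
$$\partial\tilde a=\alpha x+\beta x'.$$
Then $\alpha\,\partial x=\beta\,\partial x'$. Since $\alpha$ and $\beta$ are coprime,
$$\partial x=\beta y,\qquad \partial x'=\alpha y$$
for a cycle $y\in\tilde C(T^*,T)$ of bidegree $(0,0)$.

Differentiate the equation for $\partial\tilde a$ with respect to $U_2$, and the equation for $\partial x$ with respect to $V_1$. After reduction, minimality gives
$$\hat x=\Phi_2\hat a,\qquad \hat y=\Psi_1\hat x=\Psi_1\Phi_2\hat a.$$

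Each $A_1$-homogeneous component $y_k$ is a cycle. The relation $\alpha[y]=0$ gives $U_2[y_k]=U_1[y_{k+1}]$. Hence
$$U_2^{\,j}[y_0]=U_1^{\,j}[y_j]=0\qquad\text{for large }j.\tag{8}$$

Put $v=ey_0$. By (D), the operators $\Phi_i,\Psi_i$ are derivations of $\mathcal E$ that kill $\hat e$. So Lemma 7, applied to $\hat e\hat a$, shows that the sum in question equals $u(\hat v)$.

The element $\iota v$ is a cycle over $\tilde R$, so all $\Phi_i,\Psi_i$ kill its reduction. Proposition 5 therefore gives $\eta'\rho(\hat v)\eta'=\rho(\iota\hat v)$, and so
$$(\rho(\hat v)\eta')^2=\rho(\widehat{v\cdot\iota v}).$$

Now $[v\cdot\iota v]=eb$ with $b=[y_0\cdot\iota v]\in E$. By (8), $b$ is killed by a power of $U_2$, so $\chi_E(b)=0$. By (7), $eb$ is nilpotent. Thus $\rho(\hat v)\eta'$ is nilpotent. It commutes with $G$, so $u(\hat v)=0$. ∎

## 6. Proof of Theorem 1

The following is an elementary form of local duality.

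**Lemma 9.** *Let $C$ be a finitely generated free bigraded $R$-complex. Let $f_U,f_V:C\to R$ be chain maps of bidegrees $(-1,1)$ and $(1,-1)$. Suppose*
$$Vf_U+Uf_V=h\partial,$$
*where $h:C\to R$ is linear of bidegree $(0,0)$ and vanishes on cycles of bidegree $(0,0)$. Then there is a chain map $f:C\to R$ of bidegree $(1,1)$ that is homotopic to $f_U/U$ after inverting $U$.*

*Proof.* Let
$$I=R[U^{-1},V^{-1}]\big/\bigl(R[U^{-1}]+R[V^{-1}]\bigr).$$
Taking the coefficient of $(UV)^{-1}$ identifies $\operatorname{Hom}_R(C,I)$ with the graded $\mathbb F$-dual of $C$. Under this identification, $h/(UV)$ sends $a$ to the constant term of $h(a)$. This functional vanishes on all cycles, so it is a coboundary.

Lift a primitive to a homogeneous linear map $g:C\to R[U^{-1},V^{-1}]$. Since $C$ is free, we can write
$$h/(UV)+g\partial=k_U+k_V,$$
where $k_U$ and $k_V$ are homogeneous linear maps with values in $R[U^{-1}]$ and $R[V^{-1}]$. Composing with $\partial$ gives
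$$f_U/U+k_U\partial=f_V/V+k_V\partial.$$
This common map takes values in $R[U^{-1}]\cap R[V^{-1}]=R$. It is the required $f$. ∎

Take $C=C(T^*,T)$, and define
$$\sigma:C\to R,\qquad \sigma(a)=\operatorname{tr}_R\bigl(\rho(ea)\,\eta:N(T)\to N(T)\bigr).$$
Commutators have trace zero, so $\sigma$ is a chain map. It has bidegree $(0,0)$.

Over $\mathbb K$, which has characteristic two, the trace of a chain map equals its trace on homology. Each of $\rho(e)$, $\rho(\xi^+)$ and $\eta$ induces an isomorphism of one-dimensional spaces. Hence
$$\sigma(\xi^+)\neq0.\tag{9}$$

Let $\mathcal A:C\to C$ be the $R$-linear map that multiplies each basis element by its $A_1$-grading modulo 2. If an entry of the differential over $\tilde R$ contains a monomial with exponents $i$ in $U_1$ and $j$ in $V_1$, the $A_1$-gradings of the two basis elements differ by $i+j$ modulo 2. Therefore
$$U\Phi_1+V\Psi_1=\partial\mathcal A+\mathcal A\partial.$$

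Set
$$f_U=\sigma\Psi_1,\qquad f_V=\sigma\Phi_1,\qquad h=\sigma\mathcal A.$$
Then $Vf_U+Uf_V=h\partial$. For a cycle $a$ of bidegree $(0,0)$, Proposition 8 gives
$$h(a)=\sum_{k\text{ odd}}t(\hat e\,\hat a_k)=0.$$

Lemma 9 now provides a chain map $f:C\to R$ of bidegree $(1,1)$. By Lemma 4 and (9),
$$f(\xi^-)=U^{-1}\sigma(\Psi_1\xi^-)=\sigma(\xi^+)\neq0.$$
Hence
$$F=(1\otimes f)\circ n:CFK(K)\to CFK(K')$$
has bidegree $(0,0)$ and, by Lemma 4, is nonzero on homology over $\mathbb K$.

After inverting $UV$, both homologies are free of rank one, so this nonzero homogeneous map is an isomorphism. Exchanging $T$ and $T^*$ gives a map $F'$ in the other direction. This proves local equivalence.

Finally, restrict and project $F$ and $F'$ to the principal summands. Both composites are nonzero on the one-dimensional homology over $\mathbb K$, so neither is nilpotent. By Fitting's lemma, a non-nilpotent degree-zero endomorphism of an indecomposable complex is an automorphism. Thus $P(K)\cong P(K')$. ∎

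## 7. Proof of Theorem 3

Write $K=L(S,T)$ and $K'=L(S,T')$. Here $T'$ is obtained from $T$ by any one of the three involutions, with its arcs reversed if necessary. Apply the same operation to $S$ to obtain $S'$. Then
$$\bigl(L(S',T'),\,L(S',T)\bigr)=(K,K')\quad\text{or}\quad(rK,rK'),$$
according to whether the arcs were left alone or reversed.

Consider the undecorated polygon cobordism of the word $(S,T,S',T')$. Its 4-manifold is $S^4$ minus four balls. Its boundary knots are
$$K,\qquad -L(S',T),\qquad L(S',T'),\qquad -K'.$$

The surface consists of four discs and eight bands, so its Euler characteristic is $-4$. It is connected, because $K$ meets all four discs. As it has four boundary circles, its genus is one.

Join the boundary circles in a tree by three disjoint arcs on the surface, and remove tubular neighbourhoods of these arcs. The result is a genus-one surface in $B^4$ bounded by the connected sum of the four knots. This proves the genus bound.

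For $\lambda$ as in the theorem, we get
$$2\,|\lambda(K)-\lambda(K')|\le1.$$
Since $\lambda$ is integer-valued, $\lambda(K)=\lambda(K')$.

The invariant τ♯ is a concordance homomorphism, is insensitive to reversal, and satisfies $|\tau^\sharp|\le g_4$ [BS]. It is integer-valued by [GLW]. So it is mutation invariant. ∎

## References

[BL] J. Baldwin, A. Levine, *A combinatorial spanning tree model for knot Floer homology*, Adv. Math. 231 (2012).

[BS] J. Baldwin, S. Sivek, *Framed instanton homology and concordance*, J. Topol. 14 (2021).

[DHST] I. Dai, J. Hom, M. Stoffregen, L. Truong, *More concordance homomorphisms from knot Floer homology*, Geom. Topol. 25 (2021).

[DMS] I. Dai, A. Mallick, M. Stoffregen, *Equivariant knots and knot Floer homology*, J. Topol. 16 (2023).

[GLW] S. Ghosh, Z. Li, C.-M. M. Wong, *On the tau invariants in instanton and monopole Floer theories*, J. Topol. 17 (2024).

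[H] J. Hom, *A survey on Heegaard Floer homology and concordance*, J. Knot Theory Ramifications 26 (2017).

[KWZ1] A. Kotelskiy, L. Watson, C. Zibrowius, *Immersed curves in Khovanov homology*, arXiv:1910.14584.

[KWZ2] A. Kotelskiy, L. Watson, C. Zibrowius, *On mutation invariance in Khovanov homology*, arXiv:2602.23442.

[L1] P. Lambert-Cole, *Twisting, mutation and knot Floer homology*, Quantum Topol. 9 (2018).

[L2] P. Lambert-Cole, *On Conway mutation and link homology*, arXiv:1701.00880.

[NW] Y. Ni, Z. Wu, *Cosmetic surgeries on knots in S³*, J. Reine Angew. Math. 706 (2015).

[OS1] P. Ozsváth, Z. Szabó, *Knot Floer homology, genus bounds, and mutation*, Topology Appl. 141 (2004).

[OS2] P. Ozsváth, Z. Szabó, *Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary*, Adv. Math. 173 (2003).

[OS3] P. Ozsváth, Z. Szabó, *Holomorphic disks, link invariants and the multi-variable Alexander polynomial*, Algebr. Geom. Topol. 8 (2008).

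[Z1] I. Zemke, *Link cobordisms and functoriality in link Floer homology*, J. Topol. 12 (2019).

[Z2] I. Zemke, *Link cobordisms and absolute gradings on link Floer homology*, Quantum Topol. 10 (2019).

[Z3] I. Zemke, *Connected sums and involutive knot Floer homology*, Proc. Lond. Math. Soc. 119 (2019).

[Zi] C. Zibrowius, *On symmetries of peculiar modules; or, δ-graded link Floer homology is mutation invariant*, arXiv:1909.04267.
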